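\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\cl}{\mathfrak c}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Eu}{Eu}

\begin{document}
\title[The Selberg zeta-function with arbitrary representations]{The Selberg trace formula and Selberg zeta-function for geometrically finite Kleinian groups with arbitrary finite-dimensional representations}
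\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a geometrically finite Kleinian group and $\chi$ a finite-dimensional representation of $\Gamma$. The group may have infinite covolume, torsion, and cusps of rank one and two. No condition is placed on $\chi$, so the Euler product of the Selberg zeta-function may diverge everywhere. We show that it has a canonical sum, and we prove a trace formula for the resolvent. It follows that the sum is meromorphic in the whole plane, and we determine its order at every point.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Selberg's theory attaches to a discrete group and a representation a zeta-function, built from closed geodesics, whose zeros are spectral data. For cofinite Kleinian groups it was developed by Elstrodt, Grunewald and Mennicke \cite{EGM} for the trivial representation, and by Friedman \cite{Fr} for finite-dimensional unitary representations. For groups with one cusp, Friedman showed that the zeta-function is meromorphic if the translations have index $1$ or $2$ in the stabilizer of the cusp. For index $3$ or $4$ he obtained the meromorphy of a power, and for index $6$ he conjectured it. For finite-volume manifolds of odd dimension see \cite{Pf}.

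The hypotheses of finite covolume and unitarity have both been relaxed in special situations. In infinite volume, the divisor was computed for convex cocompact manifolds by Patterson and Perry \cite{PP} and by Bunke and Olbrich \cite{BO}. For surfaces with cusps it was computed by Borthwick, Judge and Perry \cite{BJP}, and with torsion and unitary twists by Doll and Pohl \cite{DP}. The untwisted resolvent in the presence of cusps of non-maximal rank is treated in \cite{FHP,GM}. Non-unitary representations of cocompact groups were treated by M\"uller \cite{Mu} and Spilioti \cite{Sp}. For Fuchsian groups with cusps, Fedosova and Pohl \cite{FP} proved that the Euler product converges absolutely somewhere if and only if all eigenvalues of parabolic elements have modulus one. They continued it in that case, assuming a suitable transfer operator, and left aside the question whether other representations can be reached by a regularization. See \cite{Po} for a recent survey.

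In this paper we remove both hypotheses at once, and we allow torsion. The main new case is that of infinite covolume and a representation which grows exponentially along the cusps.

We write $\HH=\{(z,r):z\in\CC,\ r>0\}$, with distance $d$, volume element $dv$ and positive Laplacian $\Delta$. Let $\Gamma\subset\PSL(2,\CC)$ be discrete and geometrically finite, possibly elementary. Let $\chi:\Gamma\to\mathrm{GL}(V)$ be a representation of dimension $n<\infty$. A function is \emph{automorphic} if $f(\gamma P)=\chi(\gamma)f(P)$. A loxodromic element $T$ has eigenvalues $a(T)^{\pm1}$ and norm $N(T)=|a(T)|^2>1$. Its centralizer is the product of an infinite cyclic group $\langle T_0\rangle$ and a group of finite order $m(T)$. The logarithmic derivative of the Euler product of \cite{EGM,Fr} is the following series over loxodromic conjugacy classes:
\begin{equation}\label{series}
\sum_{\{T\}}c_TN(T)^{-s},\qquad c_T=\frac{\tr\chi(T)\,\log N(T_0)}{m(T)\,|a(T)-a(T)^{-1}|^2}.
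\end{equation}
It need not converge anywhere. For example, let $\chi$ be a positive character with $\chi(\mu)>1$ for some parabolic $\mu$. If $\gamma$ moves the fixed point of $\mu$, then $N(\mu^k\gamma)\asymp k^2$, while $\chi(\mu^k\gamma)$ grows exponentially.

To sum the series we need some data from the cusps. Move a cusp to $\infty$, and let $\Lambda\subset\CC=\RR^2$ be its group of translations, of rank $p$. A \emph{frequency} is a vector $\xi$ in the complexification $\CC^p$ of $\RR\Lambda$ such that $\mu\mapsto e^{i\xi\cdot\mu}$ is a joint eigenvalue of $\chi(\Lambda)$. Put $q_\xi=\xi\cdot\xi\in\CC$. The frequencies form finitely many cosets of a real lattice, so $q_\xi\to\infty$ and $\arg q_\xi\to0$ as $\xi\to\infty$. Taking arguments in $(-\pi,\pi]$, we can therefore fix $\theta_\pm>0$ such that, at all cusps,
\[
-\theta_+<\arg q_\xi<\theta_-\quad(q_\xi\ne0),\qquad \theta_++\theta_-<2\pi .
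\]
Write $s=\sigma+it$, put $\omega(t)=\theta_\pm|t|$ for $\pm t\ge0$, and let
\[
\Omega=\{s:\ \sigma\ge\sigma_0,\ \omega(t)\le2\sigma\log\sigma\}.
\]

\begin{defn}
A \emph{sum} of \eqref{series} is a function $f$ which, for some $\sigma_0$ and some $c>0$, is holomorphic and bounded in $\Omega$ and satisfies
\[
f(\sigma)=\sum_{N(T)\le\sigma^2}c_TN(T)^{-\sigma}+O(\sigma^{-c\sigma})\qquad(\sigma\to+\infty).
\]
\end{defn}

In \S\ref{secSum} we show that there is at most one sum, and that it is the ordinary one if \eqref{series} converges absolutely somewhere. In \S\ref{secRes} we sum the Poincar\'e series of the Green function of $\Delta-1+s^2$ and continue it to $\CC$. Its poles are the \emph{resonances}, and $\m_\Gamma(s_0)\ge0$ denotes their multiplicity (Definition \ref{defMult}). In \S\ref{secTrace} we prove the trace formula (Theorem \ref{thmTrace}). In \S\ref{secZeta} we deduce our main result. Let $F_j=\mathrm{Sym}^{j-1}\CC^2\otimes\overline{\mathrm{Sym}^{j-1}\CC^2}$.

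\begin{thm}\label{thmMain}
Let $\Gamma$ be a geometrically finite Kleinian group and $\chi$ any finite-dimensional representation. Then \eqref{series} has a unique sum. This sum is the logarithmic derivative of a function $Z(s,\Gamma,\chi)$ which is meromorphic in $\CC$ and tends to $1$ as $s\to+\infty$. For every $s_0\in\CC$,
\begin{equation}\label{divisor}
\ord_{s_0}Z(s,\Gamma,\chi)=\m_\Gamma(s_0)-\sum_\alpha\m_{\Gamma_\alpha}(s_0)-e(s_0).
\end{equation}
Here $\Gamma_\alpha$ runs over the stabilizers of the inequivalent cusps,
\[
e(-j)=\sum_i(-1)^i\dim H^i(\Gamma,\{\Gamma_\alpha\};V\otimes F_j)\qquad(j=1,2,\dots),
\]
and $e(s_0)=0$ at all other points.
\end{thm}

The function $Z$ does not depend on $\theta_\pm$. The numbers $\m_{\Gamma_\alpha}(s_0)$ are ranks of explicit kernels and vanish outside $\frac12\ZZ$; see Proposition \ref{propModel} and Lemma \ref{lemElem}. So outside $\frac12\ZZ$ the function $Z$ is holomorphic, and its zeros are exactly the resonances.

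If $\Gamma$ is Fuchsian, the classical Selberg product is formally $Z(s-1,\Gamma,\chi)/Z(s,\Gamma,\chi)$. We thus obtain a regularization of the kind mentioned in \cite{FP}.

\begin{cor*}
For every finitely generated Fuchsian group and every finite-dimensional $\chi$, the product $\prod_{\{T_0\}}\prod_{k\ge0}\det(1-\chi(T_0)N(T_0)^{-s-k})$ sums in this way to a meromorphic function on $\CC$.
\end{cor*}

\begin{cor*}
If $\Gamma$ is cofinite and $\chi$ is unitary, then $Z(s,\Gamma,\chi)$ is meromorphic, whatever the stabilizers of the cusps.
\end{cor*}

The second corollary gives the conjecture of \cite{Fr} with exponent one. It contradicts the statement in \cite{Fr} that the zeta-function of $\PSL(2,\ZZ[e^{2\pi i/3}])$ is ramified. That statement comes from a sign error, which we locate in Remark \ref{remSign}.

We prove no bound for the growth of $Z$ outside $\Omega$. For this reason the spectral side of our trace formula is a contour integral of the trace of the resolvent, and we do not expand it as a sum over resonances.

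Several tools are borrowed. Lemma \ref{lemUnique} is an analogue of Watson's uniqueness theorem; similar domains occur for difference equations of level $1^+$ \cite{BFI}. The splitting of lattice sums is Ewald's \cite{Ew}. The use of even functions at the boundary follows Vasy \cite{Va}, and the treatment of poles follows Gohberg and Sigal \cite{GS}. The shape of the term $e(s_0)$ is suggested by \cite{PP,BO}.

\section{Summation of Divergent Series}\label{secSum}

\begin{lem}\label{lemUnique}
If $f$ is holomorphic and bounded in $\Omega$, and $f(\sigma)=O(\sigma^{-c\sigma})$ for some $c>0$, then $f=0$.
\end{lem}
\begin{proof}
Choose $\lambda$ with $(\theta_++\theta_-)/2\pi<\lambda<1$. Put $\beta=(\theta_+-\theta_-)/4\lambda$ and $w(s)=s(\log s+i\beta)^\lambda$. On the two curved sides of $\Omega$,
\[
\pm\arg w=\frac\pi2+\frac{\lambda(\pi\pm2\beta)-\theta_\pm+o(1)}{2\log|s|},
\]
which eventually exceeds $\pi/2$. Hence $\operatorname{Re}w$ is bounded above on $\partial\Omega$, say by $w_0$. For any $M>0$, the function $fe^{M(w-w_0)}$ is bounded on $\partial\Omega$. It is bounded on the real axis because $\lambda<1$. It has order at most one, so the Phragm\'en--Lindel\"of principle bounds it in each half of $\Omega$. The maximum principle then bounds it by $\sup|f|$. Letting $M\to\infty$ shows that $f=0$ where $\operatorname{Re}w>w_0$.
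\end{proof}

So \eqref{series} has at most one sum. If it converges absolutely at $\sigma_1$, its tail beyond $N(T)=\sigma^2$ is $O(\sigma^{2\sigma_1-2\sigma})$, and its ordinary value is the sum.

Fix $0<\eta<1$ with $2\eta<\theta_\pm$ and $-\theta_++2\eta\le\arg q_\xi\le\theta_--2\eta$ for all $q_\xi\neq0$. Call a function on $\Omega$ \emph{negligible} if for some $C$ it is
\[
O\bigl(C^\sigma\sigma^{-2\sigma}e^{\omega(t)-\eta|t|}\bigr).
\]
A smooth kernel is negligible if each of its derivatives is, uniformly on compact sets. We write $\approx$ for equality up to a negligible term. A negligible function is $O(\sigma^{-c\sigma})$ throughout $\Omega$, and it stays negligible when multiplied by $C^\sigma$ or by a power of $|s|$. The constants $C,c>0$ change from line to line, and $\sigma_0$ is increased when necessary.

Fix $o\in\HH$ and put
\[
\delta(\gamma)=d(o,\gamma o),\qquad B_L=\{\gamma\in\Gamma:\delta(\gamma)\le L\},\qquad L=2\log\sigma .
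\]

\begin{lem}\label{lemGrowth}
We have $\|\chi(\gamma)\|\le\exp(Ce^{\delta(\gamma)/2})$. Consequently
\[
\sum_{\gamma\in B_{L+C}}\|\chi(\gamma)\|\le C^\sigma,\qquad |c_T|\le\exp(CN(T)^{1/2}),\qquad \sum_{N(T)\le\sigma^2}|c_T|N(T)^{-\sigma}=O(e^{-c\sigma}).
\]
\end{lem}
\begin{proof}
Fix an invariant family of disjoint horoballs at the cusps, not containing $o$. By geometric finiteness, the part of the segment $[o,\gamma o]$ outside them projects into a fixed compact subset of $\Gamma\bs\HH$. Replace each passage of length $l$ through a horoball by the horocyclic arc of length $2\sinh(l/2)$. The new path also projects into a fixed compact set, and its length is at most $\delta(\gamma)+2\sinh(\delta(\gamma)/2)$. So $\gamma$ has word length $O(e^{\delta(\gamma)/2})$, which gives the first bound.

For the rest, note that $\#B_L=O(e^{2L})$, and that each loxodromic class has a representative with $\delta(T)\le\log N(T)+C$. In the last sum, the terms with $N(T)\ge e^{2C}$ are at most $N(T)^{-\sigma/2}$.
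\end{proof}

\section{The Resolvent}\label{secRes}

\subsection*{Ends and Even Functions}
Let $O\subset\mathbb P^1$ be the ordinary set of $\Gamma$. An \emph{end} is a $\Gamma$-class of cusps, or a $\Gamma$-class of points of $O$ fixed by an elliptic element. Ends of the second kind have rank $p=0$. Let $\widetilde Y$ be $\HH\cup O$ with the elliptic fixed points in $O$ removed, and let $Y=\Gamma\bs\widetilde Y$.

For each end $\alpha$ choose coordinates in which it lies at $\infty$ and its stabilizer $\Gamma_\alpha$ preserves
\[
\varrho=(r^2+|z^\perp|^2)^{1/2},
\]
where $z^\perp$ is the component of $z$ orthogonal to $\RR\Lambda$. For large $\varrho_0$ the \emph{end regions} $\Gamma_\alpha\bs\{\varrho>\varrho_0\}$ embed disjointly in $Y$ and have compact complement \cite{Bo}. An \emph{end cutoff} is a smooth function of $\varrho$, supported in an end region and equal to $1$ for large $\varrho$.

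A function on $\widetilde Y$ is \emph{even} if in half-space coordinates it is a smooth function of $(z,r^2)$. This notion is M\"obius invariant, and all $C^N$ norms refer to these variables. Let $\E$ be the space of even automorphic functions, and $\E_c$ the subspace of those with compact support in $Y$. An operator is \emph{smoothing} if, on compact sets, it maps some $C^N$ continuously to $C^\infty$.

Choose a $\Gamma$-invariant smooth function $x>0$ on $\HH$ such that $x/r$ is locally even and positive on $\widetilde Y$, and $x=r$ in the end regions. Put
\[
A=A(s)=x^{-3-s}(\Delta-1+s^2)x^{1+s},\qquad d\nu=x^{4+2s}dv .
\]
Where $x=r$ we have $A=-\nabla_z^2-\partial_r^2-(1+2s)r^{-1}\partial_r$. So $A$ acts on $\E$ and is polynomial in $s$. Kernels of operators are taken with respect to $d\nu$, and a dot denotes $\partial_s$.

Let $G$ be the operator with kernel
\[
k(P,P')=\bigl(x(P)x(P')\bigr)^{-1-s}G_s(P,P'),\qquad G_s(P,P')=\frac{e^{-sd(P,P')}}{4\pi\sinh d(P,P')}.
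\]
Off the diagonal, $k$ is even in both points and entire in $s$.

Regard $P$ as a unit timelike vector in $\RR^{1,3}$, so that $\cosh d(P,P')=\langle P,P'\rangle$. Then $\hat P=x(P)P$ is an even function on $\widetilde Y$. Every limit of the matrices $e^{-\delta(\gamma)}\gamma$ as $\gamma\to\infty$ has the form $\langle\,\cdot\,,v_-\rangle v_+$, with null vectors $v_\pm$ over the limit set. On a compact subset of $\widetilde Y^2$ we therefore have $\langle\hat P,\gamma\hat P'\rangle\asymp e^{\delta(\gamma)}$ for all but finitely many $\gamma$, and its derivatives are $O(e^{\delta(\gamma)})$. For these $\gamma$ and for $s\in\Omega$, it follows that
\begin{equation}\label{decay}
k(P,\gamma P')\text{ and each of its derivatives in }P,P',s\text{ is }O(C^\sigma e^{-\sigma\delta(\gamma)}).
\end{equation}

\subsection*{Lattice Sums}
We first treat the model $Y_\alpha=\Gamma_\alpha\bs(\HH\cup\CC)$ of an end, with $x=r$. The case of the trivial group is included. From $\int_0^\infty e^{-v\cosh d}I_s(v)\,dv=e^{-sd}/\sinh d$ we get, with $w=z-z'$,
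\begin{equation}\label{heat}
k(P,P')=\frac1{2\pi}\int_0^\infty u^se^{-u|w|^2}b_u\,du,\qquad
b_u=e^{-u(r^2+r'^2)}\sum_{l\ge0}\frac{(urr')^{2l}}{l!\,\Gamma(s+l+1)} .
\end{equation}
On $\Lambda$, the representation $\chi$ is a sum of exponentials times polynomials. For $\operatorname{Re}u>0$, Poisson summation gives
\[
\sum_{\mu\in\Lambda}\chi(\mu)e^{-u|w-\mu|^2}=\sum_\xi\Theta_\xi,\qquad
\Theta_\xi=u^{-p/2}Q_\xi\exp\Bigl(i\xi\cdot w-u|w^\perp|^2-\frac{q_\xi}{4u}\Bigr).
\]
Here $Q_\xi$ is a matrix polynomial in $w$, $\xi/u$ and $1/u$ whose coefficients depend only on the coset of $\xi$. For $p=0$ there is the single frequency $\xi=0$. For large $\sigma$ define
\begin{equation}\label{ewald}
k_\Lambda(P,P')=\frac1{2\pi}\sum_\mu\chi(\mu)\int_1^\infty u^se^{-u|w-\mu|^2}b_u\,du+\frac1{2\pi}\sum_\xi\int_0^1u^s\Theta_\xi b_u\,du .
\end{equation}
The path for $\xi$ lies on the Riemann surface of $\log u$. It leaves $0$ in the direction $\arg q_\xi$, or along the positive axis if $q_\xi=0$. Each $\Theta_\xi$ is $\Lambda$-automorphic, and the rotations in $\Gamma_\alpha$ permute the frequencies without changing $q_\xi$. Hence $\sum_{\gamma\in\Lambda\bs\Gamma_\alpha}k_\Lambda(P,\gamma P')\chi(\gamma)$ is the kernel of an operator $R_\alpha$ on automorphic functions.

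\begin{prop}\label{propModel}
\begin{enumerate}
\item $R_\alpha:\E_c(Y_\alpha)\to\E(Y_\alpha)$ continues meromorphically to $\CC$. Its poles are simple, lie in $\frac p2+\ZZ$, and have residues of finite rank. On compact sets $R_\alpha$ differs from a finite sum of translates of $G$ by a smoothing operator.
\item On compact sets, $G:C^N\to C^N$ has norm $O(C^\sigma)$ for $s\in\Omega$.
\item We have $k_\Lambda(P,P')\approx\sum_{|\mu|\le\sigma}\chi(\mu)k(P,P'+\mu)$, and this may be differentiated termwise in $s$.
\item $AR_\alpha=R_\alpha A=1$ on $\E_c(Y_\alpha)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Put $y=r^2$. The operator $T_s$ with kernel $2u^{s+1}b_u\,r'^{2s+1}dr'$ is
\[
T_sf(y)=e^{-uy}\sum_{l\geq0}\frac{(uy)^l}{l!}\,\frac{u^{s+l+1}}{\Gamma(s+l+1)}\int_0^\infty y'^{\,s+l}e^{-uy'}f(y')\,dy' .
\]
Recall that
\begin{equation}\label{gamma}
|\Gamma(a+it)|\ge\Gamma(a)e^{-\pi|t|/2}\qquad(a\ge\tfrac12).
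\end{equation}
So for $\sigma\ge0$, $T_s$ is bounded in the supremum norm, uniformly in $u>0$. Integration by parts gives
\[
\partial_yT_s=T_{s+1}\partial_y,\qquad T_s=T_{s+1}(1-u^{-1}\partial_y).
\]
Thus $T_s$ is an entire family of operators on even functions, with bounds uniform in $u\ge1$. The first part of \eqref{ewald} is the integral of $T_s$, composed with a Gaussian average in $z$, against $du/4u^2$. It is therefore entire.

The distributions $y_+^a/\Gamma(a+1)$ are entire in $a$, so $b_u\,r'^{2s+1}dr'$ is a smoothing kernel which is entire in $(s,u)$. The terms with $q_\xi\ne0$ in the second part of \eqref{ewald} are thus entire, and their sum converges. In the finitely many terms with $q_\xi=0$, expand the integrand in powers of $u$. This produces simple poles in $\frac p2+\ZZ$. The range of each residue consists of functions $e^{i\xi\cdot z}$ times polynomials of bounded degree, so it has finite dimension. The last assertion follows by comparing \eqref{ewald} with \eqref{heat}.

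(2) We have $|G_s|\le G_\sigma$, and $T_\sigma$ is an average. With \eqref{heat} this gives the case $N=0$. The general case follows because $G$ commutes with $\nabla_z$ and $\partial_yG(s)=G(s+1)\partial_y$.

(3) Let $t\ge0$; the other case is symmetric. We let the real coordinates of $z,z'$, and also $r^2,r'^2$, range over a bounded complex set. We also allow truncation at any level within distance $1$ of $\sigma$. Cauchy's estimates then take care of all derivatives. By \eqref{gamma},
\begin{equation}\label{bound}
|u^sb_u|\le(C|u|/\sigma)^\sigma e^{C|u|}e^{t(\pi/2-\arg u)} .
\end{equation}
Put $u_0=M\sigma^{-1}e^{i(\pi/2-\eta)}$, with $M$ a large constant. By Cauchy's theorem, $2\pi$ times the difference of the two sides in (3) is
\[
\sum_{|\mu|>\sigma}\chi(\mu)\int_{u_0}^\infty u^se^{-u|w-\mu|^2}b_u\,du-\sum_{|\mu|\le\sigma}\chi(\mu)\int_0^{u_0}u^se^{-u|w-\mu|^2}b_u\,du+\sum_\xi\int_0^{u_0}u^s\Theta_\xi b_u\,du .
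\]
We integrate along the ray through $u_0$, except for the finitely many $\xi$ with $|\arg q_\xi|\ge\eta/2$. For these we follow the ray $\arg u=\arg q_\xi+\pi/2-\eta$ and then the circle $|u|=|u_0|$. On all these paths the last factor in \eqref{bound} is at most $e^{(\theta_+-\eta)t}$.

Since $\|\chi(\mu)\|\le e^{C|\mu|}$ and $M$ is large, the first lattice sum is $O(\sigma^2e^{-c|u|\sigma^2})$. Up to the factor $e^{(\theta_+-\eta)t}$, the first term is therefore at most
\[
C^\sigma\sigma^{-\sigma}\int_0^\infty v^\sigma e^{-cv\sigma^2}dv\le C^\sigma\sigma^{-2\sigma}.
\]
In the other two terms the sums over $\mu$ and over $\xi$ are $O(C^\sigma|u|^{-C})$. As $|u|\le M/\sigma$ there, \eqref{bound} gives the same estimate.

(4) On a compact set the identities hold for the truncated sum. By (3) they hold up to negligible terms, and these vanish by Lemma \ref{lemUnique}.
\end{proof}

\subsection*{The Continuation of the Resolvent}
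By a distribution we mean a continuous functional on $\E_c$. Operators act on distributions from the right. Suppose that $s$ is not a pole of $R_\alpha$. A function is \emph{outgoing} at $\alpha$ if for large $\varrho$ it equals $R_\alpha f$ for some $f\in\E_c(Y_\alpha)$. A distribution is outgoing if for large $\varrho$ it equals $gR_\alpha$ for some compactly supported distribution $g$.\footnote{At a rank two cusp with $\chi(\Lambda)$ diagonalizable, the $\xi$-component of $r^{1+s}R_\alpha f$ is a multiple of $rK_s(\sqrt{q_\xi}\,r)$ for large $r$ when $q_\xi\ne0$ \cite[6.653]{GR}. It decays exponentially unless $q_\xi<0$. When $q_\xi=0$ it is a multiple of $r^{1-s}$.}

\begin{lem}\label{lemWronski}
Let $a$ be an outgoing function and $b$ an outgoing distribution, with $Aa=0$ and $bA=0$ on $\{\varrho>\varrho_1\}$. For every end cutoff $\phi$ supported in that set,
\[
R_\alpha[A,\phi]a=\phi a,\qquad b[A,\phi]a=0 .
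\]
\end{lem}
\begin{proof}
We have $[A,\phi]a=A\phi a$, and $\phi a$ differs from some $R_\alpha f$ by an element of $\E_c(Y_\alpha)$. So the first identity follows from Proposition \ref{propModel}(4). Since $bA=0$, the number $b(A\phi a)$ does not change when $\phi$ is moved further out. Far out it equals $gR_\alpha A\phi a=g(\phi a)=0$.
\end{proof}

Cover $Y$ by finitely many charts $W_i$. These are the end regions, and relatively compact sets uniformized by finite subgroups. Let $\Gamma_i$ be the group of $W_i$. Let $R_i$ be the corresponding model operator, conjugated so that it refers to $x$ instead of $r$. For finite $\Gamma_i$ it has the kernel $\sum_{\gamma\in\Gamma_i}\chi(\gamma)k(P,\gamma P')$.

\begin{thm}\label{thmRes}
There is a meromorphic family $R(s):\E_c\to\E$, $s\in\CC$, with principal parts of finite rank, such that $AR=RA=1$. For compactly supported $f$ and $g$, both $Rf$ and $gR$ are outgoing at all ends. The difference $R-R_i$ is smoothing on $W_i$. The family is holomorphic in $\Omega$, and there
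\begin{equation}\label{poincare}
R(s;P,P')\approx\sum_{\gamma\in B_L}\chi(\gamma)k(P,\gamma P').
\end{equation}
\end{thm}
\begin{proof}
Let $\{\beta_i\}$ be an even partition of unity subordinate to $\{W_i\}$. Let $\mathcal C\subset Y$ be any compact set whose interior contains the supports of all $d\beta_i$ and the complement of the end regions. Choose an even compactly supported function $\kappa$ on $\widetilde Y$ whose translates sum to $1$ over $\mathcal C$. For $f$ supported in $\mathcal C$ put
\[
U_if=R_i(\kappa_if),\qquad\kappa_i=\sum_{\gamma\in\Gamma_iB_L}\kappa\circ\gamma^{-1},\qquad U=\sum_i\beta_iU_i .
\]
For large $L$ we have $AU_if=f$ on $W_i$. So $Uf$ is outgoing, and $AU=1+S$ with $S=\sum[A,\beta_i]U_i$. The operator $S$ has range supported in $\mathcal C$. It is smoothing, because $\sum[A,\beta_i]=0$ and $U_i-U_{i'}$ is smoothing on $W_i\cap W_{i'}$.

\emph{Each $U_i$ satisfies \eqref{poincare} on $W_i\times\mathcal C$.} Consider any subset of $\Gamma$ which contains $B_{L-C}$ and on which $\sum\|\chi(\gamma)\|\le C^\sigma$. By \eqref{decay} and Lemma \ref{lemGrowth}, it may replace $B_L$ in \eqref{poincare}. This shows that the choice of lifts of $P,P'$ is irrelevant, and it proves the claim for finite $\Gamma_i$.

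At a cusp, $U_i$ is given by a sum of terms $k_\Lambda(P,\gamma P')\chi(\gamma)$ over $\gamma\in\Lambda\bs\Gamma_iB_L$. Since $\varrho$ is bounded on $\Gamma o$, we can choose representatives $\gamma\in B_{L+C}$ with $\gamma o$ in a bounded Euclidean set. Let $v$ be the null vector with $r(P)=1/\langle P,v\rangle$. As $\gamma^{-1}v$ lies over the limit set,
\[
\langle\gamma\hat P',v\rangle\asymp\langle\gamma o,v\rangle\ge c\qquad(P'\in\supp\kappa).
\]
The coordinates $z$ and $|z|^2+r^2$ are quotients of linear forms by $\langle\,\cdot\,,v\rangle$. Hence $z(\gamma P')$, $r(\gamma P')^2$ and $r(\gamma P')/x(P')$ are bounded, with all derivatives, uniformly in $\gamma$. So Proposition \ref{propModel}(3) applies uniformly. It replaces our sum by a sum over the elements $\mu\gamma$ with $|\mu|\le\sigma$. These elements include $B_{L-C}$, and $\sum\|\chi(\mu\gamma)\|\le C^\sigma$. The claim follows.

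\emph{Existence and uniqueness in $\Omega$.} By the claim, $S$ has a negligible kernel. So $R=U(1+S)^{-1}$ is defined and gives outgoing solutions. By Proposition \ref{propModel}(2), $U$ has norm $O(C^\sigma)$ in $C^N$. Hence $R-U=-U(1+S)^{-1}S$ has a negligible kernel, and \eqref{poincare} holds.

The same construction applies to the contragredient of $\chi$. Its frequencies are the $-\xi$, and its model kernels are the transposes of ours. The operator $A$ is symmetric with respect to $d\nu$. So for each smooth density $g$ supported in the interior of $\mathcal C$ there is an outgoing distribution $b$ with $bA=g$. Suppose that $a$ is outgoing and $Aa=0$. Taking for $\phi$ a sum of distant end cutoffs, we obtain from Lemma \ref{lemWronski}
\[
g(a)=b\bigl(A(1-\phi)a\bigr)=-b[A,\phi]a=0.
\]
So $a$ vanishes on $\mathcal C$, and then everywhere by the same lemma. Outgoing solutions are thus unique. In particular $R$ does not depend on the choices made, and $RA=1$. It is holomorphic, since $L$ may be kept locally constant.

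\emph{Continuation.} Freeze $L$ at its value for one large real $s$. By Proposition \ref{propModel}(1), $S$ is then a meromorphic family of compact operators on the $C^N$ sections supported in $\mathcal C$, for $\sigma>-N$. Its principal parts have finite rank, and $1+S$ is invertible at one point. By the meromorphic Fredholm theorem \cite{GS}, $(1+S)^{-1}$ is meromorphic with principal parts of finite rank. This continues $R$.

Finally, if $f$ is supported where an end cutoff $\phi$ equals $1$, uniqueness gives
\[
Rf=\phi R_\alpha f-R[A,\phi]R_\alpha f .
\]
This reduces all supports to one fixed $\mathcal C$, and it shows that $gR$ is outgoing.
\end{proof}

By Lemma \ref{lemUnique}, \eqref{poincare} determines $R$. For unitary $\chi$ and $\sigma>1$, the operator $x^{1+s}Rx^{-3-s}$ is therefore the usual resolvent. For a finite group or the stabilizer of a cusp, $R$ is the restriction of the model operator.

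\begin{defn}\label{defMult}
The multiplicity $\m_\Gamma(s_0)$ is the dimension of the space of principal parts at $s_0$ of the functions $R(s)f(s)$, where $f$ runs over the polynomials with coefficients in $\E_c$.
\end{defn}

This number does not depend on $x$. For a simple pole it is the rank of the residue. Unless $s_0$ is a negative integer, it is the usual polar multiplicity of the Green function. At the negative integers $d\nu$ itself has poles, and functionals supported on the boundary are counted as well.

\section{The Selberg Trace Formula}\label{secTrace}

We regularize the trace by comparing $\Gamma$ with finitely many elementary subgroups. Remove the regions of the cusps from $\Gamma\bs(\HH\cup O)$. This leaves a compact orbifold $X_0$; let $X_1\subset\partial X_0$ be the union of the frontiers of the removed regions. Triangulate $X_0$ so that $X_1$ and the singular set are subcomplexes. Let $\Gamma_c$ be the finite stabilizer of a lift of the open cell $c$. Define groups $\Gamma^{(i)}$ and signs $\epsilon_i$ by
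\begin{equation}\label{comb}
\sum_i\epsilon_i[\Gamma^{(i)}]=[\Gamma]-\sum_{\text{cusps }\alpha}[\Gamma_\alpha]-\sum_{c\not\subset X_1}(-1)^{\dim c}[\Gamma_c].
\end{equation}
We restrict $\chi$ to each group, and use the same coordinates at a cusp for $\Gamma$ and for $\Gamma_\alpha$. Two ends have the same \emph{type} if, in their coordinates, they have the same stabilizer and isomorphic representations. Let $\Eu$ denote the orbifold Euler characteristic, and $O^{(i)}$ the ordinary set of $\Gamma^{(i)}$.

\begin{lem}\label{lemCancel}
The signed number of ends of each type in \eqref{comb} is zero. Moreover $\sum_i\epsilon_i\Eu(\Gamma^{(i)}\bs O^{(i)})=0$.
\end{lem}
\begin{proof}
A cusp of $\Gamma$ cancels the cusp of $\Gamma_\alpha$. An end of rank zero of any $\Gamma^{(i)}$ is the terminal point of an oriented elliptic axis $\ell$ of $\Gamma$. Its stabilizer is the full group of rotations of $\Gamma$ about $\ell$. So its type depends only on the $\Gamma$-class of $\ell$. Fix this class. Let $I$ be the part of $\bar\ell$ over $X_0$, modulo the stabilizer of the oriented axis. The ends of $\Gamma_c$ belonging to the class correspond to the cells of $I$ over $c$.

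If $I$ is a circle, the signed count is zero. Otherwise $I$ is a compact interval. Let $\iota_-$ be $1$ if $\ell$ begins at a cusp and $0$ if not, and define $\iota_+$ in the same way for the terminal point. The three parts of \eqref{comb} contribute
\[
(1-\iota_+)-\iota_--(1-\iota_--\iota_+)=0 .
\]

For the second assertion, $\Eu(X_1)=0$ gives
\[
\Eu(\Gamma\bs O)=\Eu(\partial X_0)=2\Eu(X_0)=\sum_{c\not\subset X_1}(-1)^{\dim c}\,2/|\Gamma_c| .
\]
It remains to note that $\Eu(\Gamma_c\bs\mathbb P^1)=2/|\Gamma_c|$ and $\Eu(\Gamma_\alpha\bs\CC)=0$.
\end{proof}

Fix end cutoffs $\phi$ and $\psi$, the same functions of $\varrho$ at all ends of all the groups, with $\phi=1$ near $\supp\psi$. For large $\sigma$ put
\begin{equation}\label{defF}
\F_\Gamma(s)=\int_Y(1-\psi)\tr\bigl[\dot A(R-G)\bigr](P,P)\,d\nu+\sum_{\text{ends }\alpha}\Tr\bigl([A,\phi](R-R_\alpha)[A,\psi]\dot R_\alpha\bigr).
\end{equation}
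Here
\begin{equation}\label{Adot}
\dot A=x^{-3-s}\bigl(2s+[\Delta,\log x]\bigr)x^{1+s}.
\end{equation}
The computation \eqref{green} below shows that the second term of \eqref{defF} is what Green's formula makes of $\int\psi\tr\dot A(R-R_\alpha)$. So $\F_\Gamma$ is a regularization of $2s$ times the trace of the resolvent.

An elliptic element contributes to the first integrand a singularity of the order of the inverse distance to its axis, because $x$ is invariant under it. This contribution is integrable and entire in $s$. All other contributions are traces of compactly supported smoothing operators. Hence $\F_\Gamma$ is meromorphic in $\CC$. The \emph{relative trace} is
\[
\F(s)=\sum_i\epsilon_i\F_{\Gamma^{(i)}}(s).
\]

Call an even entire function $H(s)=h(1-s^2)$ \emph{admissible} if, for some $\varepsilon\in(0,1)$,
\[
|H(s)|\le C^{1+\sigma}e^{-\varepsilon|t|}\bigl(1+\sigma^{(2-\varepsilon)\sigma}e^{-\omega(t)}\bigr)\qquad(\sigma\ge0),
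\]
and put $g(y)=\frac1{2\pi}\int_\RR H(it)e^{-ity}dt$. Examples are given by
\[
g(y)=e^{-a\cosh by},\qquad\tfrac12<b<\frac\pi{\theta_++\theta_-},\qquad\arg a=\frac{b(\theta_--\theta_+)}2 .
\]
To check this for $\pm t\ge0$, move the path in $H(s)=\int g(y)e^{sy}dy$ to height $\pm\varepsilon$ in the left half-plane and to height $\pm(\theta_\pm+\varepsilon)$ in the right half-plane.

\begin{thm}[Selberg Trace Formula]\label{thmTrace}
There is a constant $E$, zero if $\Gamma$ is torsion-free, such that $\F-E$ is the sum of \eqref{series}. More precisely, in $\Omega$,
\begin{equation}\label{resTrace}
\F(s)\approx E+\sum_{N(T)\le\sigma^2}c_TN(T)^{-s}.
\end{equation}
For every admissible $H$, with $\partial\Omega$ oriented upwards,
\begin{equation}\label{testTrace}
\frac1{2\pi i}\int_{\partial\Omega}H(s)\F(s)\,ds=Eg(0)+\sum_{\{T\}}c_T\,g(\log N(T)),
\end{equation}
and both sides converge absolutely.
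\end{thm}

\subsection*{The Explicit Trace}

\begin{lem}\label{lemExplicit}
For any geometrically finite group $\Gamma$,
\[
\F_\Gamma(s)\approx\sum_{N(T)\le\sigma^2}c_TN(T)^{-s}+E_\Gamma+\sum_{\text{\rm ends }\alpha}\mathcal T_\alpha(s).
\]
Here $E_\Gamma$ is a constant coming from the elliptic classes, and $\mathcal T_\alpha$ depends only on the type of $\alpha$ and on the cutoffs.
\end{lem}
\begin{proof}
\emph{Reduction to conjugacy classes.} Insert \eqref{poincare} and Proposition \ref{propModel}(3) into \eqref{defF}. Only compact subsets of $\widetilde Y$ occur. We get
\[
\F_\Gamma\approx\sum_{\gamma\ne1}a(\gamma)\tr\chi(\gamma)+\sum_\alpha\ \sum_{\gamma\notin\Gamma_\alpha,\ \gamma'\in\Gamma_\alpha}a_\alpha(\gamma,\gamma')\tr\chi(\gamma\gamma'),
\]
with $\gamma,\gamma'\in B_L$. The coefficients are integrals which do not involve $\chi$. By \eqref{decay} they are $O(C^\sigma e^{-\sigma D})$, where the \emph{length} $D$ is $\delta(\gamma)$ or $\delta(\gamma)+\delta(\gamma')$, respectively.

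All coefficients of length greater than $L-C$ have total size $O(C^\sigma\sigma^{-2\sigma})$. By Lemma \ref{lemGrowth}, we may discard those present in our sum. We may then add those belonging to any collection of classes which meet $B_{L+C}$, since $|\tr\chi|\le C^\sigma$ on such classes. Thus
\begin{equation}\label{classes}
\F_\Gamma\approx\sum_\cl\tr\chi(\cl)\,J(\cl),\qquad J(\cl)=\sum_{\gamma\in\cl}a(\gamma)+\sum_\alpha\sum_{\gamma\gamma'\in\cl}a_\alpha(\gamma,\gamma').
\end{equation}
Here $\cl$ may run over any set of nontrivial classes which contains those meeting $B_{L-C}$ and only classes meeting $B_{L+C}$. We take all elliptic classes, the loxodromic classes with $N(T)\le\sigma^2$, and the classes of translations with $|\mu|\le\sigma$. The last choice is allowed because $r$ is bounded on $\Gamma o$.

\emph{Orbital integrals.} Fix an end. Let $K_\cl$ be the operator on its lifted region with scalar kernel $\sum_{\gamma\in\cl\setminus\Gamma_\alpha}k(P,\gamma P')$. There $AK_\cl=K_\cl A=0$. Write $\Tr_\alpha$ for the integral of the diagonal over a fundamental domain of $\Gamma_\alpha$. From $AG=1$ we get $[A,\psi]\dot G=A\psi\dot G+\psi\dot AG$. Also $G[A,\phi]K_\cl=\phi K_\cl$. Unfolding the sum over $\gamma'$ therefore gives
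\begin{equation}\label{green}
\begin{aligned}
\sum_{\gamma\gamma'\in\cl}a_\alpha(\gamma,\gamma')&=\Tr_\alpha\bigl([A,\phi]K_\cl[A,\psi]\dot G\bigr)=\Tr_\alpha\bigl([A,\phi]K_\cl\psi\dot AG\bigr)\\
&=\Tr_\alpha\bigl(\psi\dot AG[A,\phi]K_\cl\bigr)=\Tr_\alpha(\psi\dot AK_\cl).
\end{aligned}
\end{equation}
To justify these steps, undo the conjugation by $x$. The differential operators then have bounded coefficients on $\HH$, the kernels decay like $e^{-\sigma d}$, and $\chi$ does not occur. So for large $\sigma$ all sums and integrals converge absolutely.

Let $\gamma\in\cl$, with centralizer $\mathcal Z(\gamma)$. Let $\psi_\gamma$ be the sum of the lifts of $\psi$ at those fixed points of $\gamma$ which represent ends. By \eqref{Adot} and \eqref{green},
\[
J(\cl)=\int_{\mathcal Z(\gamma)\bs\HH}(1-\psi_\gamma)\bigl[(2s+[\Delta,\log x])G_s\bigr](P,\gamma P)\,dv .
\]
Put $f(P)=G_s(P,\gamma P)$. Let $X$ be the difference of the gradients of $G_s(P,\gamma P')$ in $P$ and in $P'$, taken at $P'=P$. Then $\operatorname{div}X=0$, and the commutator contributes
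\[
-\operatorname{div}\bigl(f\,\nabla\log x+(\log x)X\bigr).
\]
If $\gamma$ is elliptic, the flux through a thin tube about its axis tends to zero. Indeed $X$ is tangent to the tube, and along the axis $\nabla\log x$ is tangent to the axis. By the divergence theorem, the commutator leaves only an integral over $\supp d\psi_\gamma$, where $x=r$. We include it in the terms $\mathcal T_\alpha$.

It remains to treat $2s\int(1-\psi_\gamma)f\,dv$. For a parabolic class this depends only on the cusp, and we include it in $\mathcal T_\alpha$. Otherwise make $\gamma$ diagonal, with entries $a^{\pm1}$, $|a|\ge1$, and put $z=r\zeta$. Then
\[
\cosh d(P,\gamma P)=\cosh\log|a|^2+\tfrac12|a-a^{-1}|^2|\zeta|^2,\qquad 2s\int_\CC f\,d\zeta=\frac{|a|^{-2s}}{|a-a^{-1}|^2}.
\]
For loxodromic $\gamma=T$ we have $\psi_\gamma=0$, and we obtain $c_TN(T)^{-s}$. For an elliptic element whose axis is closed in the quotient we obtain a constant.

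For any other elliptic element, both fixed points represent ends. At each of them take the plane perpendicular to the axis at height $r=1$, in the coordinates of that end. Replace the cutoff by the characteristic function of the half-space beyond this plane. The resulting integral is a constant multiple of the signed distance between the two planes, and is independent of $s$. Each of the two corrections involves one end only. Summed over the elliptic classes, the corrections give a sum over $\alpha$ and over the elliptic classes of $\Gamma_\alpha$. We include this sum in the $\mathcal T_\alpha$.
\end{proof}

\subsection*{Completion of the Proof of the Trace Formula}
Apply Lemma \ref{lemExplicit} to each $\Gamma^{(i)}$. The elementary groups in \eqref{comb} have no loxodromic elements, and the terms $\mathcal T_\alpha$ cancel by Lemma \ref{lemCancel}. This proves \eqref{resTrace}, with $E=\sum\epsilon_iE_{\Gamma^{(i)}}$. By Lemma \ref{lemGrowth}, $\F-E=O(e^{-c\sigma})$ in $\Omega$. So $\F-E$ is the sum of \eqref{series}. In particular it does not depend on the cutoffs.

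Now let $H$ be admissible. Computing $g(y)$ on the line $\sigma=e^{y/2}$ gives $|g(y)|\le C^\sigma\sigma^{-\varepsilon\sigma}$. So the series in \eqref{testTrace} converges absolutely, by Lemma \ref{lemGrowth}. On the curved sides of $\Omega$, and beyond them in the half-plane $\sigma\ge\sigma_0$, we have $H(s)=O(e^{-\varepsilon|t|/2})$. So the integral converges absolutely.

Move the contour to the boundary of $\Omega\cap\{\sigma\ge\sigma_1\}$, and let $\sigma_1\to\infty$. The curved parts contribute $o(1)$. On the vertical part, replace $\F$ by the right side of \eqref{resTrace}. The error is
\[
O\bigl(C^{\sigma_1}(\sigma_1^{-c\sigma_1}+\sigma_1^{-\varepsilon\sigma_1})\bigr)=o(1).
\]
Extending the vertical part to the whole line costs another $o(1)$. It leaves $Eg(0)+\sum_{N(T)\le\sigma_1^2}c_Tg(\log N(T))$, and \eqref{testTrace} follows.\qed

\section{The Selberg Zeta-Function}\label{secZeta}

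It remains to compute the principal part of $\F$ at a point $s_0$. Put $\tau=s-s_0$.

\subsection*{The Topological Zeros and Poles}
For a density with a Laurent expansion in $r$ at the boundary, let $\res\int$ denote the coefficient of $\log(1/\varepsilon)$ in its integral over $\{x>\varepsilon\}$. It does not depend on $x$, and it vanishes on divergences of compactly supported vector fields with such expansions.

\begin{lem}\label{lemElem}
\begin{enumerate}
\item The poles of $G$ are at $s=-j$, $j\ge1$. The residue is
\[
\Pi f=\tfrac12x^{j-1}\res\int\Phi_j(\,\cdot\,,P')\,(x^{3-j}f)(P')\,dv(P'),\qquad\Phi_j=\frac{\sinh jd}{2\pi\sinh d}.
\]
\item For a finite group, $\m_{\Gamma_c}(-j)=\dim(V\otimes F_j)^{\Gamma_c}$ for $j\ge1$, and $\m_{\Gamma_c}=0$ elsewhere.
\item If no $q_\xi$ vanishes at the cusp $\alpha$, then $\m_{\Gamma_\alpha}=0$ everywhere. If $\chi(\Lambda)$ is unitary, then $\m_{\Gamma_\alpha}$ vanishes except for the following values, where $j\ge0$:
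\[
\m_{\Gamma_\alpha}(-j)=\dim V^{\Gamma_\alpha}\quad(p=2),\qquad
\m_{\Gamma_\alpha}(-\tfrac12-j)=\dim V^{\Gamma_\alpha}+\frac{2j\dim V^\Lambda}{[\Gamma_\alpha:\Lambda]}\quad(p=1).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{heat}, the poles are at negative integers, and for $x=r$ the function $\Pi f$ is a polynomial. So it may be computed away from $\supp f$, where the pole comes from $d\nu$. Now $G_{-j}=\Phi_j+G_j$, and $G_j=O(r'^{1+j})$ does not contribute.

(2) The function $\Phi_j$ is a multiple of the reproducing kernel of the harmonic polynomials of degree $j-1$ on $\RR^{1,3}$. These form the irreducible representation $F_j$. The range of $x^{1-j}\Pi$ is a nonzero invariant subspace, so it is all of $F_j$. Omitting finitely many boundary points does not change the range. Now take $\Gamma_c$-invariants.

(3) Only frequencies with $q_\xi=0$ produce poles. In the unitary case this means $\xi=0$, and $Q_0$ is a multiple of the projection onto $V^\Lambda$. Up to a constant, the residue is then the coefficient of $u^j$ in $e^{-u|w^\perp|^2}b_u\,d\nu$.

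For $p=1$ this coefficient is a polynomial solution in each point. Since $s\notin\ZZ$, it is determined by its value at $r=r'=0$, which is a nonzero multiple of $(z^\perp-z'^\perp)^{2j}$. So the range is isomorphic to $V^\Lambda$ tensored with the polynomials of degree at most $2j$ in $z^\perp$, and we take invariants.

For $p=2$ the range lies in the span of the solutions $1$ and $r^{2j}$, tensored with $V^{\Gamma_\alpha}$. The coefficient of $r^{2j}$ is a nonzero functional. For $j\ge1$ the constant term is a multiple of $r'^{2s+2j+1}/\Gamma(s+1)$, which vanishes at $s=-j$.
\end{proof}

\subsection*{The Spectral Trace}

\begin{lem}\label{lemPoles}
If the cutoffs are far enough out, the principal part of $\F_\Gamma$ at $s_0$ is
\[
\frac1\tau\Bigl(\m_\Gamma(s_0)-\frac{nj^2}2\Eu(\Gamma\bs O)\Bigr)+\sum_{\text{\rm ends }\alpha}\mathcal U_\alpha(\tau).
\]
Here $j=-s_0$ if this is a positive integer, and $j=0$ otherwise. The term $\mathcal U_\alpha$ depends only on the type of $\alpha$ and on the cutoffs.
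\end{lem}
\begin{proof}
\emph{A normal form.} The principal part of $R$ is a finite matrix of Laurent polynomials. Its Smith normal form gives
\begin{equation}\label{smith}
R=\sum_i\tau^{-k_i}a_i\otimes b_i+R^0,\qquad\sum_ik_i=\m_\Gamma(s_0).
\end{equation}
Here $R^0$, the functions $a_i$ and the distributions $b_i$ are holomorphic. The $a_i$ are linearly independent at $\tau=0$, and so are the $b_i$. Choose holomorphic compactly supported $f_i$ dual to the $b_i$, and $g_i$ dual to the $a_i$. Then $\tau^{k_i}Rf_i=a_i+O(\tau^{k_i})$, and similarly for $b_i$. Changing $R^0$, we may therefore assume that
\[
a_i=\tau^{k_i}Rf_i,\qquad b_i=\tau^{k_i}g_iR,\qquad b_i(f_i)=1+O(\tau).
\]
In the same way write $R_\alpha=\sum\tau^{-k_i'}a_i'\otimes b_i'+R_\alpha^0$, making the same choices for ends of the same type. Take the cutoffs beyond the supports of all the $f_i$, $g_i$ and of their analogues for $R_\alpha$. For small $\tau\ne0$, Lemma \ref{lemWronski} then applies to all of $a_i,a_i',b_i,b_i'$. With $K=R-R_\alpha$, it also applies to $Kf$ and $gK$, for $f$ and $g$ compactly supported in the end region.

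\emph{The second term of \eqref{defF}.} Each term of $\dot R_\alpha-\dot R_\alpha^0$ contains an undifferentiated factor $a_i'$ or $b_i'$. By Lemma \ref{lemWronski}, $K[A,\psi]a_i'=0$ and $b_i'[A,\phi]K=0$. So we may replace $\dot R_\alpha$ by the holomorphic family $\dot R_\alpha^0$. After that, the holomorphic part $R^0-R_\alpha^0$ of $K$ contributes no pole.

Let $a\otimes b$ be one of the $a_i\otimes b_i$ or $a_i'\otimes b_i'$. By Lemma \ref{lemWronski}, $R_\alpha^0[A,\phi]a=\phi a$. Differentiating gives
\[
\dot R_\alpha^0[A,\phi]a=\phi\dot a-R_\alpha^0\,\partial_s([A,\phi]a).
\]
The last term is an outgoing solution near $\supp\psi$, so $b[A,\psi]$ annihilates it. Therefore
\[
\Tr\bigl([A,\phi](a\otimes b)[A,\psi]\dot R_\alpha^0\bigr)=b[A,\psi]\dot a .
\]
The terms coming from $a_i'\otimes b_i'$ go into $\mathcal U_\alpha$.

\emph{The contribution of the resonance.} Adding the first term of \eqref{defF}, we find that $\tau^{-k_i}a_i\otimes b_i$ contributes $\tau^{-k_i}$ times
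\[
b_i(1-\psi)\dot Aa_i+b_i[A,\psi]\dot a_i=b_i\,\partial_s(Aa_i)-b_iA(1-\psi)\dot a_i .
\]
Since $Aa_i=\tau^{k_i}f_i$ and $b_iA=\tau^{k_i}g_i$, this equals $k_i\tau^{k_i-1}+O(\tau^{k_i})$. By \eqref{smith}, the total principal part of these terms is $\m_\Gamma(s_0)/\tau$.

\emph{The contribution of $G$.} There remains the pole of $G$ when $s_0=-j$, $j\ge1$. On the diagonal, $\Phi_j=j/2\pi$ and its gradient vanishes. By \eqref{Adot} and Lemma \ref{lemElem}(1), the contribution is
\[
-\frac n\tau\cdot\frac j{4\pi}\res\int_Y(1-\psi)(-2j+\Delta\log x)\,dv .
\]
Integration by parts moves the term with $\Delta\log x$ to $\supp d\psi$, so it goes into the $\mathcal U_\alpha$.

Let $\mathbf n$, $\mathbf K$ and $d\mathbf a$ be the unit normal, the Gaussian curvature and the area element of the boundary, for the hyperbolic metric multiplied by $x^2$. Let $f$ be even and supported in a chart, and write $x=re^u$. On the boundary, $\mathbf K\,d\mathbf a=-\nabla_z^2u\,dz$ and $\operatorname{Hess}f(\mathbf n,\mathbf n)\,d\mathbf a=(f_{rr}+\nabla_zu\cdot\nabla_zf)\,dz$. Hence
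\[
\res\int f\,dv=\frac12\int_{r=0}f_{rr}\,dz=\frac12\int\bigl(\operatorname{Hess}f(\mathbf n,\mathbf n)-\mathbf Kf\bigr)\,d\mathbf a .
\]
By a partition of unity, the outer terms agree also for $f=1-\psi$. The Hessian is then supported in the end regions, where the boundary metric is flat. By the Gauss--Bonnet theorem, $\res\int(1-\psi)\,dv$ is $-\pi\Eu(\Gamma\bs O)$ plus one term for each end, depending only on its type and on $\psi$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
By Theorem \ref{thmTrace} and Lemma \ref{lemUnique}, the meromorphic function $\F-E$ is the unique sum of \eqref{series}. It does not depend on the cutoffs, so for a given $s_0$ we may apply Lemma \ref{lemPoles} to all the groups $\Gamma^{(i)}$. The terms $\mathcal U_\alpha$ and the Euler characteristics cancel by Lemma \ref{lemCancel}. Hence the principal part of $\F$ at $s_0$ is
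\[
\frac1{s-s_0}\Bigl(\m_\Gamma(s_0)-\sum_{\text{cusps }\alpha}\m_{\Gamma_\alpha}(s_0)-\sum_{c\not\subset X_1}(-1)^{\dim c}\m_{\Gamma_c}(s_0)\Bigr).
\]
All poles are simple, with integral residues. So $\F-E=Z'/Z$ for a meromorphic function $Z$. As $\F(\sigma)-E=O(e^{-c\sigma})$, we can normalize $Z$ to tend to $1$ at $+\infty$.

By Lemma \ref{lemElem}(2), the last sum vanishes unless $s_0=-j$ with $j\ge1$. In that case it is the Euler characteristic of the complex of equivariant cochains of the pair covering $(X_0,X_1)$, with values in $V\otimes F_j$. The preimage of $X_0$ and the components of the preimage of $X_1$ are contractible, and the stabilizers of cells are finite. So this complex computes $H^*(\Gamma,\{\Gamma_\alpha\};V\otimes F_j)$, and \eqref{divisor} follows.
\end{proof}

\begin{rem}\label{remSign}
For $\sigma>0$, closing the contour in the lower half-plane gives
\[
\frac1{2\pi}\int_\RR\frac{2s}{s^2+w^2}\,\frac{\Gamma'}\Gamma(1+iw)\,dw=\frac{\Gamma'}\Gamma(1+s).
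\]
The residue at each negative integer is $-1$. The computation of the topological zeros in the arXiv version of \cite{Fr} uses the value $+1$. In the notation of that paper, with the sign corrected, the residues $\frac23l_\infty-k_\infty$ and $\frac16l_\infty+\frac12k_\infty$ found for index three become $-k_\infty$ and $-\frac12(l_\infty-k_\infty)$. For the trivial representation of $\PSL(2,\ZZ[e^{2\pi i/3}])$ these are $-1$ and $0$, in agreement with Theorem \ref{thmMain}.
\end{rem}

\end{document}
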